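\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Anc}{\mathrm{Anc}}
\newcommand{\Des}{\mathrm{Des}}
\newcommand{\Solve}{\textsc{Solve}}
\newcommand{\Build}{\textsc{Build}}
\newcommand{\Query}{\textsc{Query}}
\newcommand{\congest}{\textsf{CONGEST}}

\title{Parallel and Distributed Reachability\\ with a Cubic Work--Depth Tradeoff}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a parallel algorithm for single source reachability in digraphs with $n$ vertices and $m$ edges. Put $\nu=n^2/m$. For all constants $\eps>0$ and $w\in[0,1]$, it has work $O(m\nu^wn^\eps)$ and depth $O(\nu^{\frac{2}{27}(1-w)^3}n^\eps)$ with high probability. At $w=0$ the work is $\Ot(m)$ and the depth is $O((n^2/m)^{2/27}n^\eps)$. With nearly linear work, the best earlier depth was $n^{1/2+o(1)}$ on sparse graphs, due to Jambulapati, Liu and Sidford, and $n^{0.1+o(1)}$ on dense graphs, using fast matrix multiplication. Our algorithm is combinatorial.

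The tradeoff also yields \congest{} algorithms. On a network of hop-diameter $D$ we solve single source reachability in $\Ot(\sqrt n+Dn^{1/27+\eps})$ rounds, which is nearly optimal for $D\le n^{25/54-\eps}$. For every $D$ we come within a factor $n^{0.026}$ of the $\widetilde\Omega(\sqrt n+D)$ lower bound.
\end{abstract}

\section{Introduction}

The \emph{single source reachability problem} takes a digraph $G$ with $n$ vertices and $m\ge n$ edges, together with a vertex $s$, and asks which vertices lie on a path starting at $s$. Breadth first search (BFS) solves it with linear work but may need $n$ rounds. Repeated squaring of the adjacency matrix needs few rounds and much more work. How well the two resources can be traded is a basic question in parallel computing, and the same difficulty appears in distributed computing.

Fineman \cite{Fin18} was the first to combine nearly linear work with sublinear depth. Jambulapati, Liu and Sidford \cite{JLS19} reduced the depth to $n^{1/2+o(1)}$ and derived a distributed algorithm from their parallel one. We improve both of their main theorems. Below, $\eps>0$ and $w\in[0,1]$ are arbitrary constants.

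\begin{theorem}[Parallel Reachability]\label{thm:par}
Let $\nu=n^2/m$. Single source reachability can be solved, with high probability, in
\[
O(m\,\nu^{w}\,n^{\eps})\ \text{ work}\qquad\text{and}\qquad O\big(\nu^{\frac{2}{27}(1-w)^3}\,n^{\eps}\big)\ \text{ depth}.
\]
For $w=0$ the work can be reduced to $\Ot(m)$.
\end{theorem}

\begin{theorem}[Distributed Reachability]\label{thm:dist}
In the \congest{} model with undirected hop-diameter $D$, single source reachability can be solved, with high probability, in
\[
O\Big(n^{\frac{1+w}{2+w}+\eps}+D\,n^{\frac{2(1-w)^3}{27(2+w)}+\eps}\Big)
\]
rounds. In particular $O((\sqrt n+D)\,n^{0.026})$ rounds suffice. For $w=0$ the bound can be reduced to $\Ot(\sqrt n+Dn^{1/27+\eps})$.
\end{theorem}

The algorithms of \cite{Fin18,JLS19} add \emph{shortcut} edges that lower the diameter and then run BFS. No algorithm that adds $O(n)$ shortcuts and then runs BFS can have depth polynomially below $n^{1/4}$ \cite{BH23}. We do not lower the diameter. We use the source to decide which parts of the graph to work on, and we recurse only near the boundary of the reachable set.

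\paragraph{Paper Outline.} Section~\ref{sec:prelim} fixes notation and Section~\ref{sec:overview} explains the approach. Sections~\ref{sec:layouts} and~\ref{sec:decomp} construct a decomposition of acyclic graphs, which Section~\ref{sec:parallel} turns into a parallel algorithm. Section~\ref{sec:general} removes the assumption of acyclicity and Section~\ref{sec:distributed} treats the distributed model.

\subsection{Our Results}

With $\Ot(m)$ work, Theorem~\ref{thm:par} gives depth $n^{2/27+\eps}$ on all graphs, $n^{1/27+\eps}$ when $m\ge n^{3/2}$, and $n^{\eps}$ when $m=\Omega(n^2)$. Extra work lowers the exponent cubically. On sparse graphs, work $n^{3/2+\eps}$ gives depth $n^{1/108+\eps}$. This fast decay is what makes the general distributed bound strong, because a network can afford many more messages than rounds of global communication.

The natural goal is nearly linear work and depth $n^{o(1)}$ on every digraph. We do not reach it and we do not rule it out. We also do not claim that the constant $2/27$ is optimal, and we do not improve the shortcut constructions of \cite{JLS19}.

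\subsection{Related Work}

Table~\ref{tab} lists parallel bounds in terms of $n$ and $m$. The strongest earlier one is due to Ashvinkumar, Bernstein, Probst Gutenberg and Saranurak \cite{ABPS26}, who add transitive closures of small subproblems to the algorithm of \cite{JLS19}. With $\omega\le 9/4$ \cite{Ope26} and nearly linear work, their depth ranges from $n^{1/2+o(1)}$ on sparse graphs to $n^{0.1+o(1)}$ on dense graphs. Even if $\omega=2$, their depth at work $W$ is about $(n^2/W)^{1/2}$, while ours is at most about $(n^2/W)^{2/27}$. Hoppenworth, Li, Mahabadi and Tarnawski \cite{HLMT26} extend the bounds of \cite{ABPS26} to shortest paths. Kogan and Parter \cite{KP26} obtain polylogarithmic depth with $\Ot(T^{\omega/2})$ work, where $T$ is the size of the transitive closure; this is incomparable with our result.

\begin{table}[h]
\centering\small
\begin{tabular}{|l|c|c|}\hline
 & Work & Depth\\\hline\hline
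Parallel BFS & $O(m)$ & $\Ot(n)$\\
Transitive closure & $n^{\omega+o(1)}$ & $\Ot(1)$\\
Spencer \cite{Spe97} & $\Ot(m+n\rho^2)$ & $\Ot(n/\rho)$\\
Fineman \cite{Fin18} & $\Ot(m)$ & $\Ot(n^{2/3})$\\
Jambulapati, Liu, Sidford \cite{JLS19} & $\Ot(m)$ & $n^{1/2+o(1)}$\\
Ashvinkumar et al.\ \cite{ABPS26} & $\Ot(m+n\rho^{2\omega-2})$ & $n^{1/2+o(1)}/\rho$\\\hline
\textbf{This paper} & $\Ot(m)$ & $O(\nu^{2/27}n^\eps)$\\
\textbf{This paper} & $O(m\nu^wn^\eps)$ & $O(\nu^{\frac2{27}(1-w)^3}n^\eps)$\\\hline
\end{tabular}
\caption{Parallel reachability. Here $\nu=n^2/m$, $\rho$ is a parameter, and $\omega$ is the matrix multiplication exponent.}\label{tab}
\end{table}

In \congest{} the bound of \cite{JLS19} is $\Ot(\sqrt n+n^{1/3+o(1)}D^{2/3})$, improving on \cite{Nan14,GU15}. The shortest path algorithms of \cite{CF23,RHMGZ23} take $\Ot(\sqrt n+D)+n^{2/5+o(1)}D^{2/5}$ rounds. At $D=\sqrt n$ this is about $n^{0.6}$, compared with $n^{0.526}$ here. The lower bound $\widetilde\Omega(\sqrt n+D)$ is from \cite{DHK11}.

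We borrow several tools. Classifying vertices by their relation to random pivots, and duplicating the fringe of a search, come from \cite{Fin18,JLS19}. Lemma~\ref{lem:degree} adapts Cohen's sampling technique \cite{Coh97}. Lemma~\ref{lem:thin} uses the duality of chains and antichains \cite{GK76}, which Kogan and Parter brought to shortcut constructions \cite{KP22}. We balance two costs by Blackwell's approachability argument \cite{Bla56}. Section~\ref{sec:general} uses the light/heavy split from directed low-diameter decompositions \cite{BNW22}, and bootstraps in the spirit of the reductions to acyclic graphs in \cite{HJS26}.

\section{Preliminaries}\label{sec:prelim}

We fix a small constant $\eps>0$ and assume that $n$ is large. The notation $\Ot$ hides powers of $\log n$, whose exponents may depend on $\eps$. ``W.h.p.'' always refers to $n$. Our model is the CRCW PRAM.

We assume that $G$ is simple and has maximum degree at most $\Delta=\Theta(m/n)$. For the latter, replace each vertex by a path whose first vertices share its incoming edges and whose last vertices share its outgoing edges. This leaves $O(n)$ vertices.

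\paragraph{Digraph relations.} A \emph{sorted DAG} is an acyclic digraph given with a topological order. In a sorted DAG $X$, write $u\preceq v$ if $u$ reaches $v$, allowing $u=v$. Subsets of $X$ inherit this order. For $A\subseteq X$, let $\Des(A)$ and $\Anc(A)$ be the sets of descendants and ancestors of $A$. Computing either one is a \emph{search}. The \emph{interval} $[u,v]$ is $\Des(u)\cap\Anc(v)$. A set $R$ is \emph{closed} if $\Des(R)=R$. A computation has \emph{overhead} $M$ if it makes at most $M$ searches in $X$ and otherwise uses work $M(|X|+|E(X)|)$ and depth $M$.

\paragraph{Landmarks and pivots.} A \emph{landmark} is a set $A$ for which both searches have been run. A \emph{pivot} is a vertex that we designate as a singleton landmark. Given a family of landmarks, the \emph{signature} of $v$ records which of the sets $\Des(A)$ and $\Anc(A)$ contain $v$. Write $u\sqsubseteq v$ if every $\Des(A)$ containing $u$ contains $v$ and every $\Anc(A)$ containing $v$ contains $u$. Then $u\preceq v$ implies $u\sqsubseteq v$. A sequence is \emph{monotone} if it is nondecreasing under $\sqsubseteq$. Its signature changes at most twice per landmark.

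Given pivots and a closed set $R$, a vertex $v$ is \emph{open} if no pivot in $\Anc(v)$ lies in $R$ and every pivot in $\Des(v)$ lies in $R$. The following fact is immediate.

\begin{fact}\label{fact:open}
Let $R=\Des(A)$ and let $S$ be the set of pivots. If $v\in R\setminus\Des(R\cap S)$, then every vertex on a path from $A$ to $v$ is open. The symmetric statement holds for a search for $\Anc(A)$, with $R=X\setminus\Anc(A)$.
\end{fact}

In both cases $R\cap S$ can be read off from the signatures of $A$. We describe only forward searches. Backward searches use the same structures in reverse order.

\paragraph{Layouts.} A \emph{layout} of $U\subseteq X$ with $H$ labels partitions $U$ into \emph{cells} and gives each cell a label in $\{1,\dots,H\}$. We require that if $u\preceq v$ lie in different cells, then $u$ has the smaller label.

\begin{fact}\label{fact:layout}
If the cells are landmarks, then the requirement also holds with $\sqsubseteq$ in place of $\preceq$. Hence the signature of a vertex of $U$ determines its cell, and a monotone sequence meets at most $H$ cells.
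\end{fact}
\begin{proof}
If $u\sqsubseteq v$ and $u$ is in the cell $C$, then $v\in\Des(C)$. So $u'\preceq v$ for some $u'\in C$.
\end{proof}

\paragraph{Sampling.} To sample \emph{at rate $r$} is to keep each element independently with probability $r$. Let $L$ be a large integer multiple of $\lceil\log n\rceil$. By Chernoff bounds, for any $n^{O(1)}$ sets $I$ fixed in advance, w.h.p.\ each $I$ receives between $r|I|/2-L$ and $2r|I|+L$ samples. We use this without further comment. In particular, a set with no sample has size at most $2L/r$. A set with at least $2L$ samples has size at least $L/(2r)$, and a set with fewer has size less than $6L/r$.

\section{Overview of Approach}\label{sec:overview}

Suppose that the searches from a few pivots have been done. By Fact~\ref{fact:open}, a new search only has to deal with open vertices, which form a layer along the boundary of the reachable set. We cover all possible layers in advance by smaller \emph{pieces}. A search then recurses only into the pieces that its own layer needs.

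There are two kinds of piece. The \emph{cells} of a layout are disjoint, but a path may cross $h$ of them one after another, which costs depth. Section~\ref{sec:layouts} constructs layouts with about $h$ labels in which any boundary meets only about a $1/h$ fraction of the cells, so the lost depth is repaid by saved work. A \emph{tube} follows the boundary of the descendant set of one pivot. An open path needs very few tubes, but tubes overlap, which costs work in advance. Section~\ref{sec:decomp} proves a dichotomy. Either a tube only grazes the cells that it meets, and then it is small, or it contains a large part of each, and then a path in it crosses few cells.

Thus there are two costs: preparing all pieces, and visiting the needed ones in sequence. We price a piece with $N$ vertices and depth allowance $\Lambda$ at $N^{1+a}\Lambda^{-b}$. The dichotomy lets us keep both costs from growing whenever
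\begin{equation}\label{eq:adm}
(1-a-\tau)(b-1)\tau\le a(1+\tau)\qquad\text{for all }\tau\in[0,1-a].
\end{equation}
We call $(a,b)$ \emph{admissible} if $0\le a\le1$, $0\le b\le B:=2/\eps^2$, and \eqref{eq:adm} holds. The pair $(a,27a/2)$ is always admissible, and this is the source of the constant $2/27$. For $a\ge1/3$ one may take $b=2/(1-a)^2$, which gives the cubic tradeoff.

Constructing the pieces of $X$ requires searches in $X$ itself. We answer them with structures built for the two halves of its topological order. Each structure is used for several levels of recursion, which pays for its construction.

\section{Layouts and Thin Partitions}\label{sec:layouts}

All statements in this section hold w.h.p. The first lemma converts a bound on numbers of ancestors into small cells.

\begin{lemma}\label{lem:degree}
Let $U\subseteq X$ have at most $N$ vertices and an order-preserving labeling with $H$ values. Suppose that each vertex of $U$ has at most $\rho$ ancestors in $U$ with its own label. With overhead $\Ot(H(1+N/\rho))$ we can compute a layout of $U$ with $O(H\log^2n)$ labels and $\Ot(H(1+N/\rho))$ cells, each of size $O(\rho\log n)$.
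\end{lemma}
\begin{proof}
We treat each label class separately, so assume $H=1$. For $0\le s\le\lceil\log_2N\rceil$, sample $Q_s\subseteq U$ at rate $2^{-s}$. Let $s(v)$ be the largest $s$ for which $v$ has a descendant in $Q_s$. It exists because $Q_0=U$. The vertex $v$ has at most $9L$ descendants in $Q_{s(v)}$, since it has none in the next sample, if there is one.

Color each $Q_s$ at random with $\lceil N/\rho\rceil$ colors and search backward from each color class. Let $c(v)$ be the set of colors on the descendants of $v$ in $Q_{s(v)}$. The pair $(s(v),|c(v)|)$ is lexicographically nonincreasing along $\preceq$, and comparable vertices with equal pairs have equal sets $c(v)$. Use these pairs, in decreasing order, as labels, and split each label class into cells according to $\min c(v)$.

Give $q\in Q_s$ a weight equal to the number of its ancestors $v\in U$ with $s(v)=s$. Each weight is at most $\rho$ and the total is at most $9LN$. By a Chernoff bound each color receives weight $O(\rho\log n)$, and this bounds the size of a cell.
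\end{proof}

\begin{lemma}\label{lem:height}
Sample $Q\subseteq U$ at rate $r$. Let the \emph{height} of $v\in U$ be the size of a longest chain in $Q$ that consists of proper ancestors of $v$. Every $v\in U$ has at most $L/r+1$ ancestors in $U$ of its own height.
\end{lemma}
\begin{proof}
Fix $v$ and a value $j$, and reveal the coins in topological order. The height of a vertex is known before its coin is revealed. If $v$ has height $j$, then none of its proper ancestors of height $j$ was sampled. The probability that more than $L/r$ such coins are revealed and all fail is at most $e^{-L}$. Take a union bound over $v$ and $j$.
\end{proof}

We now construct layouts in which every closed set cuts few cells.

\begin{lemma}[Thin partition]\label{lem:thin}
Let $c$ be a constant, $h\ge1$ an integer, $Z\subseteq X$ and $N=|Z|$. Suppose that $\log^{C_0}n\le k\le N^{1/(c+2)}$ for a suitable absolute constant $C_0$. With overhead $\Ot((hk^c)^{O(1)})$ we can compute sets $Z=U_0\supseteq\dots\supseteq U_c$ and a layout of each $U_i$ with $h\log^{O(c)}n$ labels and cells of size at most $N/k^i$. For $i<c$ we also obtain pivots $S_i\subseteq U_i$, sampled at rate $r_i=k^{i+2}/N$. A vertex $v\in U_i\setminus U_{i+1}$ is said to \emph{stop at level $i$}, and it has an \emph{anchor} $\pi(v)\in S_i$ in its own cell with $\pi(v)\preceq v$. The following hold.
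\begin{enumerate}
\item[(a)] Whether $v\in U_i$ stops at level $i$, and its anchor, depend only on its cell and on its relation to the $\Ot(k^2)$ pivots of $S_i$ in that cell.
\item[(b)] If $v$ stops at level $i$, then $|[\pi(v),v]\cap Z|\ge1/r_i$.
\item[(c)] Let $F$ be any closed set. Consider the vertices $v$ that stop at level $i$ and satisfy $\pi(v)\notin F$ and $\Des(v)\cap S_i\subseteq F$. The cells of $U_i$ containing them have total size $\Ot(k^4N/h)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $U_0$ is a single cell. Suppose that $U_i$ has a layout with $H_i$ labels, and sample $S_i$. A \emph{pair} $(p,q)$ consists of two pivots $p\prec q$ of $S_i$ in the same cell. There are $\Ot(k^{i+4})$ pairs. A \emph{ladder} is a sequence of $h$ pairs $(p_1,q_1),\dots,(p_h,q_h)$ with $q_j\preceq p_{j+1}$ for all $j<h$. Greedily choose a maximal collection of ladders that uses no pair twice. This is a sequential computation on the pivots alone.

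A vertex $v\in U_i$ stops if there is a used pair $(p,q)$ such that $p\preceq v\preceq q$ and $[p,v]$ contains at least $2L$ pivots of $S_i$. Its anchor is $p$ for the first such pair. Every vertex of $U_i$ between two vertices of a cell belongs to that cell, so (a) holds. Item (b) follows from the sampling bound.

For (c), each such $v$ has a used pair $(p,q)$ in its cell with $p\notin F$ and $q\in F$. A ladder contains at most one pair of this kind, because $F$ is closed. So there are $\Ot(k^{i+4}/h)$ such cells, each of size at most $N/k^i$.

It remains to lay out $U_{i+1}$. Sample $Q\subseteq U_{i+1}$ at rate $r_i/12$. We claim that $Q$ has no chain of size $(6L+1)(h+H_i)$. Such a chain meets at most $H_i$ cells of $U_i$, each in a consecutive stretch. It therefore contains $h$ disjoint runs $x_0\prec\dots\prec x_{6L}$, each inside one cell. In each run, the intervals $[x_0,x_{2L}]$, $[x_{2L},x_{4L}]$ and $[x_{4L},x_{6L}]$ each contain at least $2L$ vertices of $Q$. So each contains at least $6L/r_i$ vertices of $U_i$, and hence at least $2L$ pivots of $S_i$. Take a pivot $p$ from the first interval and a pivot $q$ from the third. The pair $(p,q)$ is unused, since otherwise $x_{4L}$ would have stopped. The $h$ pairs obtained in this way form a ladder, contradicting maximality.

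Label $U_{i+1}$ by height with respect to $Q$. Lemmas~\ref{lem:height} and~\ref{lem:degree} give a layout with $H_{i+1}=O((h+H_i)\log^3n)$ labels and cells of size $O(\log^2n/r_i)\le N/k^{i+1}$.
\end{proof}

\section{The Decomposition}\label{sec:decomp}

In this section $k=2^{\lceil\sqrt{\log_2n}\rceil}$, so $k$ exceeds every power of $\log n$ and is $n^{o(1)}$. We fix an admissible pair $(a,b)$ and put $a'=a+\eps$.

\subsection{A Single Split}

\begin{lemma}\label{lem:split}
There is $M_0=k^{O_\eps(1)}$ with the following property. Let $\lambda\in[0,1]$, $Z\subseteq X$ and $N=|Z|\ge M_0$. With overhead $M_0$ we can compute at most $M_0$ landmarks, including some pivots, and at most $M_0$ subsets of $Z$ called \emph{children}, each of size at least $N/M_0$. The children are grouped into $\Ot(1)$ \emph{moves}. Each move has parameters $g,t,p,q\in[1/M_0,M_0]$ with $t\ge1$, which do not depend on $Z$.

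For a closed set $R$, a \emph{routing rule} sends each open vertex of $Z$ to a child containing it. The rule depends only on the signature of the vertex and on which pivots lie in $R$. For $R$ fixed in advance, w.h.p.\ every move satisfies the following.
\begin{enumerate}
\item[(i)] Each of its children has size at most $N/g$. Their total size is at most $pN$. Those that receive a vertex have total size at most $qN$.
\item[(ii)] Any monotone sequence of open vertices is sent to at most $t$ of its children.
\item[(iii)] The \emph{costs} $P=\log p-a'\log g$ and $Q=\log q+b\log t-a'\log g$ satisfy
\[\lambda P+(1-\lambda)Q\le-\log k.\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K=k^{C_1}$ for an integer $C_1=C_1(\eps)$ chosen at the end. Put
\[
c_1=\lceil2B/\eps\rceil,\qquad c_2=\lceil2c_1(1+B)/\eps\rceil,\qquad c=C_1c_2,\qquad \tau=\max(\lambda-a,0).
\]
The symbols $\lesssim$ and $\gtrsim$ hide a factor $k^{O(1)}$ with an \emph{absolute} exponent. Intervals are taken inside $Z$. All cells constructed below are made landmarks.

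\paragraph{Pivots and partitions.} Sample pivots $W$ at rate $K/N$. For $0\le s\le s^*:=\log_2K^{c_1}$, sample pivots $W_s$ at rate $2^s/N$, and let $W_{-1}=\emptyset$. Put $\Gamma_s=\max(2^s,K)$. An interval that avoids $W\cup W_{s-1}$ has size at most $4LN/\Gamma_s$. For each $s$ apply Lemma~\ref{lem:thin} with $h_s=\lceil\Gamma_s^\tau\rceil$, and call the result the $s$-th partition.

Call $v$ \emph{isolated} if no $x\in W_{s^*}$ has both $x\preceq v$ and $\Des(x)\cap W=\Des(v)\cap W$. Label the isolated vertices by $-|\Des(v)\cap W|$. Each has at most $2LN/K^{c_1}$ ancestors with its own label. Lemma~\ref{lem:degree} lays them out with $\lesssim K$ labels and cells of size $\lesssim N/K^{c_1}$.

\paragraph{Tubes.} For $x\in W_s$, the \emph{tube} $Y_{s,x}$ is the set of $v\succeq x$ such that $[x,v]$ avoids $W\cup W_{s-1}$, the vertex $v$ stops in the $s$-th partition, and $x\not\preceq\pi(v)$. Lemma~\ref{lem:thin}(c) with $F=\Des(x)$ gives $|Y_{s,x}|\lesssim N/h_s$. Every vertex of the tube has at most $4LN/\Gamma_s$ ancestors in it.

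We construct sets $Y_{s,x}=Y^0\supseteq\dots\supseteq Y^{c+1}$, where $Y^j$ has a layout with $\Ot(1)$ labels and cells of size at most $\sigma_j=k^{1-j}N/\Gamma_s$. For $Y^0$ use Lemma~\ref{lem:degree}. Given $Y^j$ with $j\le c$, sample pivots from it at rate $k^2/\sigma_j$. A vertex with at least $2L$ of these pivots among its ancestors in its own cell \emph{settles at $j$}. It then has at least $\sigma_j/k^2$ ancestors in that cell. The other vertices form $Y^{j+1}$. They have at most $6L\sigma_j/k^2$ ancestors in their cells, so Lemma~\ref{lem:degree} gives the next layout. The vertices of $Y^{c+1}$ settle at $c+1$.

\paragraph{Routing.} Let $v$ be open. If $v$ is isolated, send it to its cell in the layout of isolated vertices. These cells form the move $\mathsf{iso}$.

Otherwise consider $R^+=\{u\in Z:\Des(u)\cap W\subseteq R\}$. This set contains $v$ and is closed within $Z$. Since $v$ is not isolated, $W_{s^*}\cap R^+\cap\Anc(v)\ne\emptyset$. Let $s$ be least such that $W_s\cap R^+\cap\Anc(v)\neq\emptyset$, and let $x$ be the first pivot in this set. The interval $[x,v]$ lies in $R^+\cap\Anc(v)$, so it avoids $W_{s-1}$. It also avoids $W$, because a pivot of $W$ in it would belong to $R$, and $v$ is open. The set $R^+\cap\Anc(v)$ depends only on $R$ and $W$, so the minimality of $s$ gives, w.h.p.,
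\begin{equation}\label{eq:few}
|W_s\cap R^+\cap\Anc(v)|\le9L.
\end{equation}
Now consult the $s$-th partition.
\begin{itemize}
\item If $v$ never stops, send it to its cell of $U_c$. These cells form the move $\mathsf{rest}(s)$.
\item If $v$ stops at level $i$ and $x\preceq\pi(v)$, send it to its cell of $U_i$. These cells form the move $\mathsf{cell}(s,i)$.
\item Otherwise $v\in Y_{s,x}$, and $v$ settles at some $j$. Send it to its cell of $Y^j$. These cells, over all $x\in W_s$, form the move $\mathsf{tube}(s,j)$.
\end{itemize}
By Fact~\ref{fact:layout} and Lemma~\ref{lem:thin}(a), the rule depends only on the stated data. In a monotone sequence of vertices that all use the same $s$, every chosen pivot $x$ is an ancestor of the last vertex. By \eqref{eq:few}, at most $9L$ different pivots $x$ are chosen.

We will verify (i) and (ii) for each move, together with $g\gtrsim K$ and
\begin{equation}\label{eq:goal}
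\lambda\log p+(1-\lambda)(\log q+b\log t)\le(a+\eps/2)\log g+O(B\log k).
\end{equation}
These give (iii) once $C_1$ is large enough. Write $\Gamma=\Gamma_s$ and $h=h_s$.

\paragraph{Moves with very small children.} For $\mathsf{iso}$ we have $p=q=1$, $t\lesssim K$ and $g\gtrsim K^{c_1}$. For $\mathsf{rest}(s)$ and $\mathsf{tube}(s,c+1)$ we have $p,q,t\lesssim K^{c_1}$ and $g=K^{c_2}$. The choices of $c_1$ and $c_2$ give \eqref{eq:goal}.

\paragraph{The move $\mathsf{tube}(s,j)$ for $j\le c$.} Here $g\gtrsim\Gamma$ and $t\lesssim1$. There are $\lesssim\Gamma$ tubes, so $p\lesssim\Gamma/h$. We claim that $q\lesssim1/h$.

For each cell that receives a vertex, fix one such vertex $v$. Call its ancestors in the cell \emph{witnesses}. They make up at least a $1/k^2$ fraction of the cell. For $y\in X$ let $\kappa(y)=|W_s\cap R^+\cap\Anc(y)|$. A witness $u$ has $\kappa(u)\le9L$ by \eqref{eq:few}. It is therefore a witness for at most $9L$ cells, one for each possible $x$. Moreover $\kappa(\pi(u))<\kappa(u)$, because $x\preceq u$ and $x\not\preceq\pi(u)$. So one of the $9L$ closed sets $\{y:\kappa(y)\ge l\}$, $1\le l\le 9L$, contains $u$ but not $\pi(u)$. By Lemma~\ref{lem:thin}(c) there are $\lesssim N/h$ witnesses in all, which proves the claim.

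Up to $O(B\log k)$, the left side of \eqref{eq:goal} is at most $\lambda\log\Gamma-\log h\le(\lambda-\tau)\log\Gamma\le a\log\Gamma$.

\paragraph{The move $\mathsf{cell}(s,i)$.} Here $g=k^i$ and $p=1$. Lemma~\ref{lem:thin}(c) with $F=R$ gives $q\lesssim1/h$, since routed vertices are open. If $v$ uses this move, then $[\pi(v),v]\subseteq[x,v]$, and Lemma~\ref{lem:thin}(b) gives $k^{i+2}\ge\Gamma/(4L)$. We discard the moves for which this inequality fails, so $g\gtrsim\Gamma$.

A monotone sequence uses $\lesssim h$ cells, by Fact~\ref{fact:layout}. For a second bound, fix $x$ and let $v'$ be the last vertex of the sequence that uses this move with this $x$. The anchors of all such vertices lie in $[x,v']$, an interval of size $\lesssim N/\Gamma$. It contains $\lesssim g/\Gamma$ pivots of $S_i$. Distinct cells have distinct anchors. Hence $t\lesssim\min(h,g/\Gamma)$.

Thus there is $u\in[0,\tau]$ with $t\lesssim\Gamma^u$ and $g\gtrsim\Gamma^{1+u}$. For \eqref{eq:goal} it suffices that
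\[
(1-\lambda)(bu-\tau)\le a(1+u).
\]
This is linear in $u$ and holds at $u=0$. At $u=\tau>0$ we have $1-\lambda=1-a-\tau$, and it becomes \eqref{eq:adm}.

Finally, the overhead and the numbers of landmarks and children are $k^{O_\eps(1)}$. Pad every child with arbitrary vertices of $Z$ up to size $N/M_0$, leaving the routing unchanged. If the exponent of $M_0$ is large enough, this at most doubles $p$ and $q$.
\end{proof}

\subsection{Composing Splits}

A single split controls only one weighted average of the two costs, and a path may alternate many times between different moves. Composing splits removes both defects.

For disjoint subsets of $X$, the \emph{piece graph} has an edge from $T$ to $T'\ne T$ whenever $X$ has an edge from $T$ to $T'$.

\begin{lemma}[Decomposition]\label{lem:decomp}
There is $M=k^{O_\eps(1)}$, with $M\ge k$, such that the following holds w.h.p.\ for $|X|\ge n^\eps$. With overhead $M$ we can compute at most $M$ pivots and a family of \emph{pieces} $T\subseteq X$ with \emph{speeds} $t_T\in[1,M]$. Each vertex is in at most $M$ pieces, and
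\[
\sum_T|T|^{1+a'}\le|X|^{1+a'}/k.
\]
Let $R$ be a closed set fixed in advance. Given which pivots lie in $R$, we can select, with overhead $M$ and no searches, disjoint \emph{active} pieces that contain all open vertices and satisfy
\[
\sum_{T\text{ active}}t_T^{\,b}\,|T|^{1+a'}\le|X|^{1+a'}/k.
\]
Every walk in the piece graph of the active pieces has $\sum1/t_T\le1/4$. In particular, this graph is acyclic.
\end{lemma}

\begin{proof}
Let $d=d(\eps)$ be a large constant. Starting from $X$, apply Lemma~\ref{lem:split} recursively to obtain a tree of depth $d^2$. All searches are made in $X$. Every node has at least $n^\eps/M_0^{d^2}\ge M_0$ vertices. The \emph{type} $\theta$ of a node is the sequence of moves leading to it, and $t(\theta)$ is the product of their parameters $t$. There are $\Ot(1)$ types. We take $M_0\geq k$.

\paragraph{Choosing $\lambda$.} For a type $\theta$, let $y\in\mathbb R^2$ be the sum of the vectors $(P+\log k,\,Q+\log k)$ over its moves, and let $y^+$ be its coordinatewise positive part. At a node of this type choose $(\lambda,1-\lambda)$ proportional to $y^+$, or arbitrarily if $y^+=0$. By (iii), the next vector $z$ has $\langle y^+,z\rangle\le0$. Hence
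\[
\|(y+z)^+\|^2\le\|y^++z\|^2\le\|y^+\|^2+\|z\|^2.
\]
Here $\|z\|\le C\log k$ with $C$ independent of $d$. So for each leaf type, the sum of the costs $P$ and the sum of the costs $Q$ are both at most $(Cd-d^2)\log k$.

\paragraph{Pieces.} Nodes at depths $0,d,\dots,d^2-d$ are \emph{checkpoints}. The \emph{region} of a checkpoint consists of the checkpoint and its descendants at distance less than $d$. Partition each leaf by signature with respect to all landmarks in the regions of the checkpoints above it. The parts are the pieces. A piece in a leaf of type $\theta$ has speed $M_0^{4d}t(\theta)$.

Given $R$, route each vertex down from the root for as long as it is open for the pivots of its current node. A vertex that is open for all pivots arrives at a leaf. If one vertex of a piece arrives at the leaf of that piece, then all its vertices do, and we call the piece active. A vertex has only one route, so active pieces are disjoint.

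Apply (i) along each type and sum over types. Each of the two sums in the lemma is at most
\[
\Ot(1)\cdot M_0^{4dB}\cdot k^{Cd-d^2}\cdot|X|^{1+a'},
\]
which is at most $|X|^{1+a'}/k$ when $d$ is large.

\paragraph{Walks.} Fix a walk through active pieces. A \emph{run} of a node is a maximal consecutive stretch of the walk whose routes pass through that node. Consider one run of a checkpoint. Its pieces have well-defined signatures for all landmarks of the region, and these signatures form a monotone sequence.

Fix the next $d$ moves, with parameters $t_1,\dots,t_d$. By (ii) and induction, the run visits at most $t_1\cdots t_j$ nodes reached by the first $j$ of these moves. Consider a run of a node reached by all $d$ moves. Either it starts with the checkpoint's run, or the route of the preceding piece diverges from its route at one of the visited nodes with $j<d$. In the second case the signature for that node's landmarks changes, which happens at most $2M_0$ times per node. So there are at most $3dM_0\,t_1\cdots t_d$ such runs.

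It follows that the nodes of type $\theta$ at depth $id$ have at most $(3dM_0)^it(\theta)$ runs in total. Two consecutive pieces in the same leaf differ on a landmark in the region of a checkpoint above it. In one run of a checkpoint this happens at most $2M_0^{d+1}$ times. Hence the walk has at most
\[
(3dM_0)^d\,(1+2dM_0^{d+1})\,t(\theta)\le M_0^{3d}\,t(\theta)
\]
pieces of leaf type $\theta$. Summing over types gives $\sum1/t_T\le\Ot(M_0^{-d})\le1/4$.
\end{proof}

\section{Parallel Algorithm}\label{sec:parallel}

In this section the input is a sorted DAG with at most $n$ vertices and maximum degree at most $\Delta\le n$. Subsets denote induced subgraphs. Until Section~\ref{sec:linear}, $k$ and $M$ are as in Lemma~\ref{lem:decomp}.

\subsection{Algorithm Description}

The algorithm is guided by a function $F(e,x)$ whose gradient is Lipschitz and always has the form $(a,-b)$ with $(a,b)$ admissible. Every call has an \emph{allowance} $\Lambda$ and a \emph{potential}
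\[
\Phi(X,\Lambda)=|X|^{1+\eps}\,n^{F(\log_n|X|,\ \log_n\Lambda)}.
\]
A set is \emph{small} if its size is at most a given threshold, which is at least $n^\eps$. Calls to \Solve{} on small sets are \emph{terminal} and use a given base algorithm. We may also declare calls with a low allowance terminal. Let $J$ be a constant with $k^{J/2}\ge M^{2B+2}$.

\medskip\noindent\textbf{$\Solve(X,A,\Lambda)$.} If the call is terminal, use the base algorithm. Otherwise put $\Lambda'=\Lambda/M^2$, run $\Build_J(X,\Lambda')$, and return $\Query_J(X,A,\Lambda')$.

\medskip\noindent\textbf{$\Build_j(X,\Lambda')$.} If $j=0$ or $X$ is small, do nothing. Otherwise:
\begin{enumerate}
\item Split the topological order of $X$ into halves $X_1,X_2$ and run $\Build_j(X_i,\Lambda')$ on both in parallel.
\item Apply Lemma~\ref{lem:decomp} to $X$, taking $(a,-b)$ to be the gradient of $F$ at $(\log_n|X|,\log_n\Lambda')$. Answer each search by two successive calls $\Query_j(X_i,\cdot,\Lambda')$.
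\item Run $\Build_{j-1}(T,\Lambda')$ on all pieces $T$ in parallel.
\end{enumerate}

\noindent\textbf{$\Query_j(X,A,\Lambda)$.} If $j=0$ or $X$ is small, return $\Solve(X,A,\Lambda)$. Otherwise:
\begin{enumerate}
\item Determine the pivots in $R=\Des(A)$ and mark their descendants.
\item Select the active pieces and form their piece graph.
\item Process each active piece $T$ after its predecessors. Call $\Query_{j-1}(T,\cdot,\Lambda/t_T)$, with sources the vertices of $T$ that are in $A$ or have a marked in-neighbor, and mark the result.
\item Return the marked vertices.
\end{enumerate}

\subsection{Work and Depth Bound}

\begin{lemma}\label{lem:recursion}
W.h.p.\ $\Solve(X,A,\Lambda)$ is correct, and the potentials of all calls that it generates sum to at most $n^{o(1)}\Phi(X,\Lambda)$. If all allowances are at least $1$ and terminal calls have depth at most $\beta$, where $\beta\ge n^\eps$, then its depth is at most $2\beta\Lambda$.
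\end{lemma}
\begin{proof}
Every marked vertex is reachable. By Fact~\ref{fact:open}, a reachable vertex not marked through a pivot has a path from $A$ inside the active pieces, and the pieces are processed in the order of this path. So the algorithm is correct whenever the piece graphs are acyclic.

A search has only one correct answer. We may therefore analyze the execution in which every recursive call returns that answer. In this execution the sources given to a decomposition are independent of its own coins, so Lemma~\ref{lem:decomp} applies to every query. In each use below the total potential is polynomial in $n$ and bounds the number of calls, so a union bound suffices.

\emph{Potential.} Let $X$ be decomposed with allowance $\Lambda'$. Its queries have allowances $\Lambda\in[\Lambda'/M^J,\Lambda']$. We claim that
\begin{equation}\label{eq:pot}
\sum_T\Phi(T,\Lambda')\le\frac{\Phi(X,\Lambda')}{\sqrt k},\qquad\sum_{T\text{ active}}\Phi(T,\Lambda/t_T)\le\frac{\Phi(X,\Lambda)}{\sqrt k}.
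\end{equation}
Put $C=(B+2)/\eps$. The function $F$ is nondecreasing in $e$, and $b\le B$. So pieces smaller than $|X|/M^C$ contribute at most a fraction $M^{1+B-C\eps}=1/M$ to either sum. For the other pieces, both arguments of $F$ are within $O(\log k/\log n)$ of the point at which the gradient was taken. Replacing $F$ by its linear approximation changes $\Phi$ by a factor $n^{O((\log k/\log n)^2)}=O(1)$. Lemma~\ref{lem:decomp} now gives \eqref{eq:pot}. Also, the two halves of $X$ have total potential at most $(2/3)^\eps\Phi(X,\Lambda')$.

Consider one non-terminal call to \Solve{} and the calls it generates, down to the next calls to \Solve. Its $\Build_j$ calls have total potential $O(k^{-(J-j)/2})\Phi(X,\Lambda')$. Each makes at most $M$ searches. The non-terminal calls to \Solve{} below a $\Query_j$ call have at most a fraction $k^{-j/2}$ of its potential. Since $\Phi(X,\Lambda')\le M^{2B}\Phi(X,\Lambda)$, the next non-terminal calls to \Solve{} have total potential at most
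\[
O\big(M^{2B+1}k^{-J/2}\big)\,\Phi(X,\Lambda)\le\Phi(X,\Lambda)/2.
\]
All the calls considered have total potential $M^{O(1)}\Phi(X,\Lambda)$. Summing the geometric series proves the first bound.

\emph{Depth.} We show by induction that \Solve{} and \Query{} have depth at most $2\beta\Lambda$. In a query, give the piece $T$ a time slot of length $4\beta\Lambda/t_T$, which is enough to collect its sources and make the recursive call. Walks in the piece graph have at most $M$ pieces. So $M$ rounds of Bellman--Ford compute the earliest start time of each slot, and all slots end within time $\beta\Lambda$. The rest of the query has depth $n^{o(1)}\le\beta$.

The call $\Build_J$ has $O(\log^Jn)$ successive stages, each of depth $O(M\beta\Lambda')$. As $\Lambda'=\Lambda/M^2$, this and the final query fit within $2\beta\Lambda$.
\end{proof}

Outside its recursive calls, a non-terminal call on $X$ does $n^{o(1)}|X|\min(\Delta,|X|)$ work. We now apply Lemma~\ref{lem:recursion} twice. The constants in $O(\eps)$ are absolute.

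\begin{lemma}\label{lem:quadratic}
A search in $X$ can be done w.h.p.\ with work $|X|^2n^{O(\eps)}$ and depth $n^{O(\eps)}$.
\end{lemma}
\begin{proof}
The pair $(1,1/\eps)$ is admissible. Take $F=e+(4\eps-x)/\eps$ and $\Lambda=n^{4\eps}$. Let sets of size at most $n^\eps$ be small, and use BFS on them. Allowances never increase, so every call has potential at least the square of its size. The total potential is at most $n^{o(1)}|X|^{2+\eps}\le n^3$. A call with allowance below $1$ would have potential above $n^4$, so there is none.
\end{proof}

\begin{lemma}\label{lem:tradeoff}
Put $\nu=n/\Delta$. A search in $X$ can be done w.h.p.\ with work $\Delta|X|\nu^wn^{O(\eps)}$ and depth $\nu^{\frac2{27}(1-w)^3}n^{O(\eps)}$.
\end{lemma}
\begin{proof}
For $0\le a\le1-\eps$ define
\[
b(a)=\begin{cases}27a/2&a\le1/3,\\ 2/(1-a)^2&a\ge1/3.\end{cases}
\]
This function is convex, differentiable and at most $B$.

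We check that $(a,b(a))$ is admissible. Write $a=1-2z-z^2$ with $z>0$, and put $b^*=1+a/z^2=(1-2z)/z^2$. For $b=b^*$, the right side of \eqref{eq:adm} exceeds the left by $a(\tau-z)^2/z^2\ge0$. So it suffices that $b(a)\le b^*$. We have
\[
b^*-\frac{27a}{2}=\frac{(3z-1)^2(3z^2+8z+2)}{2z^2}\ge0.
\]
If $a\ge1/3$, then $z<0.3$, and $b^*(1-a)^2=(1-2z)(2+z)^2\ge0.4\cdot2.3^2>2$.

For $x\ge0$ define
\[
F(e,x)=\max_{0\le a\le1-\eps}\big[a(e-\log_n\Delta)-b(a)x-\eps a^2\big].
\]
The objective is strongly concave in $a$. So the maximizer is unique and Lipschitz in $(e,x)$, and the gradient of $F$ is $(a,-b(a))$ at the maximizer. Also $F\ge0$.

Let sets of size at most $\Delta n^\eps$ be small, and let calls to \Solve{} with $\Lambda\le n^{\eps^3}$ be terminal as well. Use Lemma~\ref{lem:quadratic} as the base algorithm. An allowance falls by a factor $n^{o(1)}$ between successive calls to \Solve, so allowances stay at least $1$. If $x\le\eps^3$, then the choice $a=1-\eps$ shows that $F\ge e-\log_n\Delta-4\eps$. Hence every call, terminal or not, does work at most $\Delta n^{O(\eps)}$ times its potential.

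Start with $\Lambda=\nu^{\frac2{27}(1-w)^3}$. Then the initial value of $F$ is at most
\[
\log_n\nu\cdot\max_a\Big[a-\tfrac2{27}(1-w)^3\,b(a)\Big].
\]
The bracket is nondecreasing for $a\le1/3$. For $a\ge1/3$, put $y=1-a$. The AM--GM inequality gives
\[
\frac y2+\frac y2+\frac{4(1-w)^3}{27y^2}\ge1-w,
\]
so the bracket is at most $w$. The initial potential is therefore at most $|X|^{1+\eps}\nu^w$, and Lemma~\ref{lem:recursion} finishes the proof.
\end{proof}

\subsection{Nearly Linear Work}\label{sec:linear}

Fix a small constant $\eta>0$. By Lemma~\ref{lem:tradeoff} with $w=0$, there is an algorithm $\mathcal A$ that searches $X$ with work $O(\Delta|X|n^\eta)$ and depth $\Lambda_0=O(\nu^{2/27}n^\eta)$. We use cells alone to shrink the total input of $\mathcal A$ by a factor $n^\eta$. In this subsection $c=\lceil1/\eta\rceil$ and $k=\lceil\log^Cn\rceil$ for a large constant $C=C(\eta)$.

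\begin{lemma}\label{lem:cellsonly}
Let $|X|\ge n^\eta$. With overhead $\Ot(1)$ we can compute, w.h.p., pivots and a layout of $X$ with at most $k^9$ labels and cells of size at most $2|X|/3$. Call a cell \emph{large} if its size exceeds $|X|/k^c$. For every closed set, the large cells that contain an open vertex have total size at most $|X|/k$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:thin} with $Z=X$ and $h=k^6$. For $v\in U_i$, form the pair consisting of its label and the difference between the numbers of pivots of $S_i$ in its cell that are below it and above it. Take $S_c=\emptyset$. Let $\psi_i(v)$ be the lexicographic rank of this pair. It is order-preserving on $U_i$ and takes $\Ot(k^8)$ values. Extend it to $X$ by taking the maximum over ancestors in $U_i$, or $0$ if there are none. This needs one search per value.

Let $\psi$ be the sum of the $\psi_i$ and the indicator of the second topological half of $X$. If $u\preceq v$ and $\psi(u)=\psi(v)$, then all summands agree. By Lemma~\ref{lem:thin}(a) and induction on $i$, the two vertices then leave the sets $U_i$ at the same level, or both lie in $U_c$, and they share their last cell. Use $\psi$ as the label, and split each label class by last cell and by half. A large cell lies in a cell of some $U_i$ with $i<c$ and consists of vertices that stop there. Lemma~\ref{lem:thin}(c) bounds the total size in question by $\Ot(|X|/k^2)$.
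\end{proof}

\begin{lemma}\label{lem:linear}
A search can be done w.h.p.\ with work $\Ot(\Delta n)$ and depth $\nu^{2/27}n^{O(\eta)}$.
\end{lemma}
\begin{proof}
The \emph{cell tree} of $X$ is obtained by applying Lemma~\ref{lem:cellsonly} recursively until sets have size below $n^\eta$. It has $O(\log n)$ levels, each consisting of disjoint sets.

Suppose that the tree is available. To search at a node, first mark the descendants of the reachable pivots. Then go through the labels in order, and recurse in parallel into those cells of the current label that contain an open vertex. Use BFS at the leaves. Once a branch has entered $j_0=\lceil2\eta\log_kn\rceil$ large cells, call $\mathcal A$ instead of recursing. This is correct by Fact~\ref{fact:open}.

Give a visited set $Y$ the weight $|Y|k^{j/2}$, where $j$ counts the large cells on its branch. From one level to the next the total weight grows by a factor of at most $1+k^{-1/2}$, so it stays $O(|X|)$. The inputs of $\mathcal A$ thus have total size $\Ot(|X|n^{-\eta})$, and the work is $\Ot(\Delta|X|)$. A branch enters at most $\eta\log_kn+1$ cells that are not large. It therefore has $3\eta\log_kn+O(1)$ steps, and the depth is $\Ot(n^{27\eta}\Lambda_0)$.

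We build cell trees for sets of size at most $n^{i\eta}$ by induction on $i\le c$. The case $i=1$ is trivial. Work level by level, treating the nodes of a level in parallel. For a node of size at most $n^{(i-1)\eta}$, use the induction hypothesis. For a larger node, cut its topological order into $O(n^\eta)$ consecutive blocks of size at most $n^{(i-1)\eta}$, and build their cell trees by induction. Answer the $\Ot(1)$ searches of Lemma~\ref{lem:cellsonly} by searching these blocks in order. Each step of the induction multiplies work and depth by $O(\log n)$, and adds $\Ot(\Delta|X|)$ work and $\Ot(n^{28\eta}\Lambda_0)$ depth. The induction has a constant number of steps.
\end{proof}

\section{General Digraphs}\label{sec:general}

\begin{lemma}\label{lem:reduction}
Reachability in a digraph $G$ with $n$ vertices and maximum degree $\Delta$ reduces, w.h.p., to $\Ot(1)$ searches in sorted DAGs with $O(n)$ vertices and maximum degree $O(\Delta)$. The additional work is $\Ot(\Delta n)$ and the additional depth is $\Ot(1)$.
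\end{lemma}
\begin{proof}
A \emph{bag} is a set of vertices inside one strongly connected component of $G$. An \emph{$\ell$-cover} is a list of bags such that the vertices of each path with at most $\ell$ edges can be assigned, in order, to bags containing them whose positions in the list never decrease. Its \emph{size} is the total size of its bags. Listing all singletons twice gives a $1$-cover of size $2n$.

\paragraph{From a cover to a DAG.} Let $X\subseteq V(G)$ and intersect the bags with $X$. Represent each bag by a path through an in-copy of each member and then an out-copy of each member. Suppose that $u=v$, or that $uv$ is an edge of $G[X]$. Join the out-copy of $u$ in one bag to the in-copy of $v$ in a later bag if neither vertex occurs in a bag between the two. The result is a sorted DAG of maximum degree $O(\Delta)$.

Write $u\leadsto v$ if an in-copy of $u$ reaches an out-copy of $v$. This relation is reflexive and implies reachability in $G$. It holds whenever $G[X]$ has a path from $u$ to $v$ with at most $\ell$ edges. So an $n$-cover lets us finish with one search. It suffices to turn an $\ell$-cover of size at most $2n$ into a $2\ell$-cover of size at most $2n$.

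Let $\leadsto_j$ be the $j$-fold composition of $\leadsto$. Given values on the vertices of a DAG, the minimum value among the ancestors of every vertex can be found with $O(\log n)$ searches. Run a binary search on the ranks of the values at all vertices at once, deleting edges between vertices whose current ranges differ. Minima over $\leadsto_j$ are obtained by repeating this $j$ times.

\paragraph{Splitting a set.} We recursively cover the paths with at most $2\ell$ edges in $G[X]$. A singleton needs one bag. For $|X|\ge2$, let $r=\lceil\log^3n\rceil$. Use $O(\log n)$ random vertices to estimate, within $0.05$, the fraction of $X$ that each vertex reaches under $\leadsto_r$ and the fraction that reaches it. A vertex is \emph{out-light} if the first estimate is at most $0.55$, \emph{in-light} if the second is, and \emph{heavy} otherwise. One of these classes contains at least a third of $X$. The in-light case is symmetric to the out-light case.

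In the out-light case, give the out-light vertices random distinct ranks. For $0\le j\le r-2$, let $\mu_j(v)$ be the least rank of an out-light $u$ with $u\leadsto_jv$, or $\infty$ if there is none. Call $v$ \emph{stable at $j$} if $\mu_j(v)=\mu_{j+2}(v)$. Each level set of $\mu_j$ has size at most $2|X|/3$. As $j$ grows, $\mu_j(v)$ changes $O(\log n)$ times w.h.p., since each change gives a new record in a random permutation.

In the heavy case, fix a heavy vertex $x$. Every heavy $v$ has $x\leadsto_{2r}v\leadsto_{2r}x$. For $2r\le j\le3r$, put $\mu_j(v)=2$ if $x\not\leadsto_jv$, put $\mu_j(v)=1$ if $x\leadsto_jv\leadsto_jx$, and put $\mu_j(v)=0$ otherwise. Call $v$ stable at $j$ if neither of its two relations to $x$ changes between $j$ and $j+2$.

In both cases each vertex is unstable for an $O(1/\log^2n)$ fraction of the values of $j$. Let the \emph{weight} of a vertex be its number of occurrences in the old cover. Choose $j$ so that the set $I$ of unstable vertices has an $O(1/\log^2n)$ fraction of both the size and the weight of $X$.

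If $u$ precedes $v$ on a path of $G[X]$ with at most $2\ell$ edges, then $u\leadsto_2v$. Hence $\mu_j$ is nonincreasing on the stable vertices of such a path. Let $X_1,X_2,X_3$ be the stable vertices whose value is above, equal to, and below a threshold. The threshold is a median of $\mu_j$ in the out-light case and $1$ in the heavy case. The path splits into three possibly empty subpaths that lie in $X_1\cup I$, $X_2\cup I$ and $X_3\cup I$, in this order. We may take the middle one to begin and end in $X_2$.

Output the concatenation of recursive covers of these three sets. In the heavy case, replace the middle cover by the single bag $\{v:x\leadsto_{j+2}v\leadsto_{j+2}x\}$. This bag is a subset of $X_2\cup I$ and contains the middle subpath.

\paragraph{Cost.} Every recursive call is on at most $(2/3+o(1))|X|$ vertices, so there are $O(\log n)$ levels. Total size and total weight grow by a factor $1+O(1/\log^2n)$ per level. The new cover therefore has size $(1+o(1))n$. The DAGs on one level have $O(n)$ vertices in total, and we search their disjoint union.
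\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:par}]
Combine Lemma~\ref{lem:reduction} with Lemma~\ref{lem:tradeoff}, or with Lemma~\ref{lem:linear} when $w=0$. Use $\Delta=\Theta(m/n)$ and rescale $\eps$ and $\eta$.
\end{proof}

\section{Distributed Reachability in the \congest{} Model}\label{sec:distributed}

In this model every vertex is a processor that knows its incident edges. In each round it may send $O(\log n)$ bits along each of them, in either direction. Each vertex must learn whether $s$ reaches it. We use two standard tools, as stated in \cite[Section~6]{JLS19}.
\begin{itemize}
\item Any $K$ messages can be broadcast to all vertices in $O(K+D)$ rounds.
\item Given a set $T$ and a number $h$, in $\Ot(|T|+h)$ rounds every vertex can learn which vertices of $T$ it reaches, and is reached by, within $h$ edges.
\end{itemize}

As in \cite{Nan14,GU15,JLS19}, we run a parallel algorithm on a sampled skeleton graph. The point of the next lemma is that communication depends only on the numbers of vertices in the subproblems. We therefore get the tradeoff for sparse graphs even though the skeleton may be dense.

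\begin{lemma}\label{lem:board}
Suppose that each vertex of an $\alpha$-vertex digraph knows its incident edges, and that in one \emph{step} the vertices may publish any number of $O(\log\alpha)$-bit messages. Single source reachability can be solved, with high probability in $\alpha$, using $O(\alpha^{\frac2{27}(1-w)^3+\eps})$ steps and $O(\alpha^{1+w+\eps})$ messages. For $w=0$, $\Ot(\alpha)$ messages suffice.
\end{lemma}
\begin{proof}
Run the algorithms above with $n=\alpha$, without reducing degrees. Keep all state public except the edges. This includes the coins, covers, signatures, layouts, schedules and marks. A vertex of the input graph acts for all its copies in Lemma~\ref{lem:reduction}. It knows their incident edges, since these are determined by its own edges and the public cover.

Outside Lemma~\ref{lem:quadratic}, edges are needed in three places: in BFS, in testing whether a vertex has a marked neighbor, and in the Bellman--Ford rounds that schedule the pieces. For the last, it suffices in each round that every vertex publishes the latest finishing time among the other pieces containing one of its neighbors on the relevant side. Each of these operations uses one message per participating vertex, and BFS uses one message per vertex in total. So the number of messages obeys our work bounds with $\Delta$ replaced by $1$, and the number of steps obeys our depth bounds.

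Accordingly, take $\Delta=1$ in the potential and size threshold of Lemma~\ref{lem:tradeoff}. In a terminal call on $X$, publish all $O(|X|^2)$ edges in place of running Lemma~\ref{lem:quadratic}. The proofs of Lemmas~\ref{lem:tradeoff}, \ref{lem:linear} and~\ref{lem:reduction} then give the stated bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Put $\alpha=n^{1/(2+w)}$. Sample vertices at rate $\alpha/n$ and add $s$, obtaining a set $T$ of size $\Theta(\alpha)$. Let $h=\Theta((n/\alpha)\log n)$. The skeleton has vertex set $T$, with an edge from $u$ to $v$ if $G$ has a path from $u$ to $v$ of at most $h$ edges. Its vertices learn their incident edges in $\Ot(\alpha+n/\alpha)$ rounds.

Fix a path from $s$ to each reachable vertex. W.h.p.\ every $h$ consecutive vertices on these paths include a vertex of $T$. So a vertex is reachable exactly when it is within $h$ edges of a skeleton vertex that $s$ reaches in the skeleton. Every vertex can decide this once the answer on the skeleton is public.

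Simulate each step of Lemma~\ref{lem:board} by a broadcast. The total number of rounds is
\[
\Ot(n/\alpha)+O\big(\alpha^{1+w+\eps}+D\,\alpha^{\frac2{27}(1-w)^3+\eps}\big).
\]
As $n/\alpha=\alpha^{1+w}=n^{(1+w)/(2+w)}$, this is the claimed bound. For $w=0$ the terms not involving $D$ are $\Ot(\sqrt n)$. For $w=0.106$ we have $\frac{1+w}{2+w}<0.5252$ and $\frac{2(1-w)^3}{27(2+w)}<0.0252$, which gives $O((\sqrt n+D)n^{0.026})$.
\end{proof}

\end{document}
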